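\documentclass[12pt]{amsart}

\usepackage{amssymb}

\numberwithin{equation}{section}

\newcommand{\bE}{\mathbb{E}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\xx}{\mathbf{x}}
\newcommand{\yy}{\mathbf{y}}
\newcommand{\eps}{\varepsilon}
\newcommand{\brho}{\bar\rho}

\theoremstyle{plain} \newtheorem{Theo}{Theorem}[section]
\theoremstyle{plain} \newtheorem{Lem}[Theo]{Lemma}
\theoremstyle{plain} \newtheorem{Prop}[Theo]{Proposition}
\theoremstyle{remark} \newtheorem{Rem}[Theo]{Remark}

\begin{document}

\title[Triple reactions on the line]{Random walks on the line that coalesce or annihilate in threes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study random walks on $\bZ$ that coalesce or annihilate only when three of them meet, a reaction for which dimension one is critical. We prove that the density is $A\sqrt{\log t/t}+B/\sqrt t+o(1/\sqrt t)$, where $A$ and $B$ are the universal constants predicted by the renormalization group. We also find the pair correlation, and we obtain a two-term expansion of the equilibrium density under Poisson immigration.
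\end{abstract}

\maketitle

\section{Introduction}

Put an independent Poisson number of particles at each site of $\bZ$, and let the particles move as independent continuous time random walks with variance $\sigma^2t$ at time $t$. Two particles at the same site do not interact. Any three particles at the same site {\em react} at rate $\lambda\in(0,\infty]$, and a reaction removes $k$ of the three, where $k\in\{1,2,3\}$ is fixed. Thus $k=3$ is annihilation, and $k=1,2$ are the two kinds of coalescence. Write $\rho(t)$ for the expected number of particles at a site at time $t$.

The corresponding system with pair reactions is well understood, largely because of duality. Its density was found in every dimension in \cite{BG80}, and its local structure in \cite{Ar81}. On the line, Evans and Zhou \cite{EZ04} describe the whole law of nearest neighbour coalescing walks by a duality between balls and boxes. They use it to show that coalescing Brownian motions with Poisson immigration at rate $h$ have an equilibrium density proportional to $h^{1/3}$. Pfaffian and determinantal formulas are also available \cite{TZ11,Sn26,PTZ26}. Van den Berg and Kesten \cite{BK00} found a way to the density in high dimensions that avoids duality. Their method was taken to the plane for pair reactions in \cite{LTZ18}, and to threshold reactions in higher dimensions in \cite{St01}.

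No such duality or exact formula is known for triple reactions on the line. The relative position of three walks is a planar walk, so this is the critical dimension \cite{KMOR84}, and the rate equation $\rho'=-k\lambda\rho^3/6$ should be wrong by a logarithm. A density of order $\sqrt{\log t/t}$ was predicted in \cite{Kr94,Le94}, and Lee \cite{Le94} computed a universal amplitude with the renormalization group. Numerical work \cite{bA93,OSLB95} supported a logarithmic correction but appeared to contradict the amplitude. Vollmayr-Lee and Gildner \cite{VG06} attributed the discrepancy to a second universal term, produced by fluctuations and smaller only by a factor $\sqrt{\log t}$. To our knowledge neither term has been established rigorously.

We prove both predictions. Whatever the reaction rate and the initial density,
\[
\rho(t)=\left(\frac{\sqrt3\,\log t}{2\pi k\sigma^2t}\right)^{1/2}
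+\frac{9\sqrt\pi\,(5-k)}{64\,\sigma\sqrt t}+o(t^{-1/2}).
\]
The walks need not be nearest neighbour. We also identify the leading term of the pair correlation and show that the particles locally form a Poisson process. With immigration at a small rate $h$, the equilibrium density is of order $(h\log(1/h))^{1/3}$, and again we find the first two terms.

The main difficulty is that an interval of length $\sqrt t$ holds only about $\sqrt{\log t}$ particles, and we have no correlation inequality to stop them from gathering in clumps separated by large holes. We first show that holes exceed $\sqrt t$ by at most a power of $\log t$. A comparison principle, valid even where the density is far below its typical value, then fills the holes. This gives enough concentration to close the hierarchy of correlation functions. The upper bound in Section \ref{crude} adapts the halving argument of \cite{BG80}, and the use of a renormalized reaction rate over short time steps follows \cite{BK00}. The final calculation is the one-loop calculation of \cite{Le94,VG06}.

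Section \ref{rw} constructs the system and states the main theorem. Section \ref{crude} rules out crowded intervals and long empty ones, and Section \ref{conc} shows that the local density is concentrated. The theorem is proved in Section \ref{corr}. Section \ref{imm} treats Poisson immigration.

\section{Random walks with triple reactions}
\label{rw}

Throughout, the walk is symmetric and irreducible and has bounded jumps. The initial density is $\rho_0\in(0,\infty)$. Write $p_t(x)$ for the transition probabilities and $P_t$ for the semigroup. On a function of several sites, $P_t$ acts on each coordinate. For a configuration $\omega$ we put $P_t\omega(x):=\sum_{y\in\omega}p_t(x-y)$. We use freely the local central limit theorem, Gaussian tail bounds, and the estimate $p_t(x)\le Ct^{-1/2}e^{-c|x|/\sqrt t}$ for $t\ge1$, in which a difference in $x$ gains a factor $t^{-1/2}$ and a derivative in $t$ gains $t^{-1}$. Three walks started at one site are together, up to time $t\geq 1$, for an expected time
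\[
G(t):=\int_0^t\sum_xp_v(x)^3\,dv=\frac{\log t}{2\pi\sqrt3\,\sigma^2}+O(1).
\]

Give each particle $i$ a {\em free path} $X_i$, which continues after the particle is removed. For a set $A$ of three particles, let $\Lambda_A$ be Lebesgue measure restricted to the times at which their free paths are together. The triple {\em rings} at the time $\tau_A$ when $\Lambda_A([0,\cdot\,])$ first exceeds an independent exponential variable of rate $\lambda$; if $\lambda=\infty$, this is the first meeting time. The triple also carries an independent uniform $k$-subset $V_A$. If all members of $A$ are alive at time $\tau_A$, then $V_A$ is removed. Simultaneous rings are treated in random order. In a bounded time interval, infinitely many edges on each side of the origin are crossed by no free path, so these rules define the process.

We often restart this construction at a later time, with the particles then alive and fresh clocks. The strong Markov property gives
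\begin{equation}\label{up}
\bP\{A\text{ is together at some time in }[v_1,v_2]\}\le\frac{\bE\Lambda_A([v_1,v_2+w])}{G(w)}.
\end{equation}
Splitting $[0,s]$ at $\tau_A$ gives
\begin{equation}\label{low}
\bE\Lambda_A([0,s])\le(G(s)+1/\lambda)\,\bP\{\tau_A\le s\}.
\end{equation}

Let $\eta_t$ be the configuration of living particles. For $\xx\in\bZ^n$, let $\rho_n(t;\xx)$ be the expected number of ordered $n$-tuples of distinct particles of $\eta_t$ located at $x_1,\ldots,x_n$.

\begin{Theo}\label{main}
Let $\lambda\in(0,\infty]$ and $k\in\{1,2,3\}$. As $t\to\infty$,
\begin{equation}\label{dens}
\rho(t)=\left(\frac{\sqrt3\,\log t}{2\pi k\sigma^2t}\right)^{1/2}
+\frac{9\sqrt\pi\,(5-k)}{64\,\sigma\sqrt t}
+O\left(\frac{1}{\sqrt t\,(\log t)^{1/400}}\right).
\end{equation}
Uniformly in $x$,
\begin{equation}\label{pair}
\begin{split}
\rho_2(t;0,x)-\rho(t)^2
&=-\frac{(5-k)\rho(t)}{2t}\int_0^t\Bigl(\frac vt\Bigr)^{3/2}p_{2(t-v)}(x)\,dv\\
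&\qquad+O\left(\frac{\rho(t)}{\sqrt t\,(\log t)^{1/400}}\right).
\end{split}
\end{equation}
The positions of the particles, multiplied by $\rho(t)$, converge in distribution to a Poisson process of unit intensity on $\bR$.
\end{Theo}

The exponent $1/400$ has no significance. For the proof we fix a large time $T$ and put
\begin{gather*}
L:=\log T,\qquad \ell:=\log L,\qquad g:=\frac{L}{2\pi\sqrt3\,\sigma^2},\qquad\kappa:=\frac k6,\\
\brho(t):=\Bigl(\frac{g}{2\kappa t}\Bigr)^{1/2},\qquad
\zeta:=Te^{-3\ell^2},\qquad \eps:=L^{-1/100},\qquad\delta:=L^{-1/400}.
\end{gather*}
Then $\brho'=-\kappa\brho^3/g$, and $\brho(T)$ is the first term of (\ref{dens}) at $t=T$. Also $G(v)=g+O(\ell^2)$ for $\zeta\le v\le 2T$.

Estimates involving $T$ hold uniformly for $t\in[TL^{-C_0},T]$, for any fixed $C_0$. Constants may depend on $C_0$, on the model, and on the order of a moment. A quantity is {\em negligible} if it is $O(L^{-B})$ for every $B$, densities being measured in units of $T^{-1/2}$. An event holds {\em with overwhelming probability} (w.o.p.) if its complement has negligible probability. We may intersect $L^{O(1)}$ such events.

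\section{Crowded intervals and empty intervals}
\label{crude}

\begin{Lem}\label{crowd}
There are $c,C>0$ such that $\bP\{\eta_t(I)>M\}\le2e^{-cM}$ whenever $t\ge2$, $I$ is an interval of length at most $\sqrt t$, and $M\ge C\sqrt{\log t}$.
\end{Lem}

\begin{proof}
Put $b:=\sqrt t/2$, take $I=[0,2b]$, and restart at time $t/4$. Suppose that at that time each block $[jb,(j+1)b)$ holds at most $2M(1+|j|)$ particles. We claim that if $t\ge t_*$, with $t_*$ and $C$ large, then the conditional probability that $\eta_t(I)>M$ is at most $3e^{-c_1M}$.

Let $J:=[-Kb,Kb]$. Let $N_1$ be the number of free paths that visit $J$ by time $t$. Let $N_2$ be the number that end in $I$ without having stayed in $J$ throughout. Both are sums of independent indicators. Fix $K$ so large that $\bE N_2\le M/8$. Then $\bE N_1\le K'M$ for a constant $K'$. Outside an event of probability $2e^{-c_1M}$ we have $N_1\le2K'M$ and $N_2\le M/2$. If also $\eta_t(I)>M$, then $J$ contains more than $M/2$ living particles at all times.

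Cut the time interval into periods of length $D^2$, where $D:=\lceil24Kb/M\rceil$. If $J$ holds $M/2$ living particles at the start of a period, then grouping neighbours produces at least $M/20$ disjoint triples of diameter at most $D$. By (\ref{low}), each of these rings during the period with probability at least $c/\log(2+D)$, independently of the others. When one rings, at least one of its members is removed during the period. So the total number of such rings is at most $N_1$. But as long as $J$ stays crowded, this number dominates a binomial variable with mean at least
\[
\frac{cM(b/D)^2}{\log(2+D)}.
\]
This exceeds $4K'M$, by the choice of $t_*$ if $D=1$ and by the choice of $C$ otherwise. The Chernoff bound proves the claim.

Take $c=c_1/2$. For $t\le t_*$ the lemma follows from domination by the free Poisson system, after enlarging $C$. If it holds at time $t/4$, then
\[
\bP\{\eta_t(I)>M\}\le\sum_j2e^{-2cM(1+|j|)}+3e^{-c_1M}\le2e^{-cM},
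\]
which completes the induction.
\end{proof}

The particles of $\eta_t$ are among the free continuations of those of $\eta_{t/2}$. Hence Lemma \ref{crowd} and H\"older's inequality give
\begin{equation}\label{mom}
\sup_\xx\rho_n(t;\xx)\le C_n\Bigl(\frac{\log t}{t}\Bigr)^{n/2}.
\end{equation}
In the same way, the Chernoff bound shows that for any given interval $I$ of length $w\sqrt t$, with $L^{-1/4}\le w\le1$,
\begin{equation}\label{count}
\eta_t(I)\le Cw\sqrt L\qquad\text{w.o.p.}
\end{equation}

\begin{Lem}\label{hole}
An interval of length $\sqrt t\,(\log t)^{14}$ is empty at time $t$ with probability $O(1/t)$.
\end{Lem}

\begin{proof}
In this proof take $T=t$. If $k\le2$, start with a particle near the middle of the interval. Follow it until it is removed, then follow a survivor of that reaction, and so on. The resulting path is a random walk, and the assertion follows.

Let $k=3$. Let $\eta^x$ be the system with one extra initial particle at $x$, all other paths and clocks being shared with $\eta$. Its law has density $\eta_0(x)/\rho_0$ with respect to that of $\eta$, where $\eta_0(x)$ is counted before any reaction. So Lemma \ref{crowd} applies to it with a smaller $c$. We claim that, outside an event of probability $O(t^{-2})$, the two systems differ at time $t$ only within distance $\xi:=C\sqrt t\,L^8$ of $x$, and their numbers of particles there differ by $1$ modulo $3$.

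We divide time into steps. In each step we find, on each side of the current region of disagreement, an edge that no living particle of either system crosses. Outside these two edges the systems continue to agree. Between them, each system loses a multiple of three particles.

Up to time $L^{10}$ use steps of length $1/L$. The number of free jumps across a given set of $L^2$ consecutive edges during a step has exponential moment $e^{O(L)}$. So one of these edges is uncrossed, except with probability $e^{-cL^2}$. In this phase the region grows by $O(L^{13})$.

At a time $v\ge L^{10}$ use a step of length $v/L^8$. Except with probability $e^{-cL^2}$, each interval of length $\sqrt v$ within distance $t$ of $x$ holds at most $L^2$ particles of each system, no nearby particle moves further than $\sqrt v/L^3$, and no distant particle comes near. Then only $O(\sqrt v/L)$ of the edges in such an interval are crossed. So the region grows by $O(\sqrt v)$ in this step. There are $O(L^8)$ steps each time $v$ doubles, and the claim follows.

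Now take sites $x_1,\ldots,x_m$ spaced $3\xi$ apart, with $m=\lceil L^4\rceil$. Let $E_j$ be the event that at time $t$ there is no particle within distance $\xi$ of any of $x_1,\ldots,x_j$. By the claim, if $\eta\in E_j$ then $\eta^{x_j}\in E_{j-1}\setminus E_j$, outside an event of probability $O(t^{-2})$. Truncating the density at $\eta_0(x_j)=L^2$ gives
\[
\bP(E_j)\le\rho_0^{-1}L^2\bigl(\bP(E_{j-1})-\bP(E_j)\bigr)+O(t^{-2}).
\]
Therefore $\bP(E_m)\le(1+\rho_0/L^2)^{-m}+O(mt^{-2})=O(1/t)$.
\end{proof}

\begin{Rem}
Lemma \ref{hole} falls short of the true density by a power of $\log t$. This will be enough, because $G$ is essentially constant while time is multiplied by a power of $\log t$.
\end{Rem}

\section{Concentration of the density}
\label{conc}

Restart the system at time $t$, and put $s:=\eps t$ and $r:=\eps^2t$. Call a triple {\em active} if $\zeta\le\tau_A\le s$. By (\ref{up}) and (\ref{mom}), the expected number of triples within distance $L^2\sqrt T$ of the origin that ring before time $\zeta$ is negligible.

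\begin{Lem}\label{active}
Let $\omega$ be a finite configuration with $P_v\omega\le m/\sqrt{v\wedge r}$ for all $v\ge\zeta$. Suppose that $m\ge1$ and $\theta:=m^2/(\eps L)\le1$. For $\cD\subset\omega$, let $N_\cD$ be the number of active triples of $\omega$ that meet $\cD$. Let $N^*$ be the number of pairs of distinct active triples that overlap. Then
\[
\bE N_\cD\le C|\cD|\theta,\qquad
\|N_\cD\|_p\le C_p(1+|\cD|\theta),\qquad
\bE N^*\le C|\omega|\theta^2.
\]
\end{Lem}

\begin{proof}
Suppose that the paths and clocks of some {\em old} particles are known up to a stopping time $v_0\in[\zeta,s]$. The other, {\em new}, particles are independent of this information. We count triples that are together at some time in $[v_0,s]$, using (\ref{up}) with $w=\zeta$. For triples made of one given particle and two new ones, the expected number is at most
\[
\frac Cg\int_\zeta^{2s}\frac{m^2}{v\wedge r}\,dv\le C\theta.
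\]
For triples made of two given old particles and one new one, it is at most
\[
\frac Cg\int_{v_0}^{2s}\frac{m\,dv}{\sqrt{v-v_0}\,\sqrt{v\wedge r}}\le\frac{Cm(\ell^2+\eps^{-1/2})}g\le C\theta.
\]
The first assertion follows by taking $v_0=\zeta$. The third follows by conditioning on the earlier triple of a pair at the time it rings. For the second, sum over $p$ distinct active triples in the order in which they ring. Given the first $p-1$, the last either consists of old particles, which leaves at most $C_p$ choices, or is of one of the two kinds above. This bounds the ratio of successive factorial moments by $C_p(1+|\cD|\theta)$.
\end{proof}

We follow the smoothed density through one step. Put $r':=(1+\eps)r$, $S:=s+r'$, $\gamma:=\eps^{4/3}$, and
\[
u:=P_r\eta_t,\qquad u':=P_{r'}\eta_{t+s}.
\]
For $y\ge0$, and for nonnegative functions $w$ on $\bZ$, define
\[
\phi(y):=y\Bigl(1-\frac{\kappa s}g\min\Bigl\{y^2,\frac{\ell^2L}t\Bigr\}\Bigr),\qquad
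\Phi w:=\frac1s\int_r^{s+r}P_{S-v}\,\phi(P_{v-r}w)\,dv.
\]
For large $T$ the function $\phi$ is increasing and $1$-Lipschitz.

\begin{Prop}\label{step}
With overwhelming probability, for all $|x|\le L\sqrt T$,
\[
(1-\gamma)\Phi u(x)-L^{0.27}t^{-1/2}\le u'(x)\le\Phi u(x)+\gamma(L/t)^{1/2}.
\]
\end{Prop}

\begin{proof}
By (\ref{count}), $u'$ and $\Phi u$ are w.o.p.\ Lipschitz on this range with constant $L^{O(1)}/T$. Checking $L^{O(1)}$ points therefore suffices, and we may fix $x$ provided that we leave some slack in the error terms.

Let $J$ be the interval of radius $\ell\sqrt s$ about $x$, and let $\omega$ be the part of $\eta_t$ in $J$. Condition on $\eta_t$. By (\ref{count}) we may assume that $|\omega|\le C\ell\sqrt{\eps L}$ and that Lemma \ref{active} applies with $m=C\eps\sqrt L$, so that $\theta=C\eps$. In particular $P_v\omega\le C\sqrt{L/t}$ for $v\ge r$. We may also assume that the conditional expected number of triples of $\omega$ that ring before $\zeta$ is negligible.

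Put $f(v,z):=p_{S-v}(x-z)$. For $v\le s+\zeta$ we have $f\le F:=C/(\eps\sqrt t)$. Set
\[
U:=\sum_{i\in\omega}f(s,X_i(s)),\qquad
W:=\sum_{A\subset\omega\text{ active}}\ \sum_{i\in V_A}f(s,X_i(s)).
\]
An active triple that overlaps no other ringing triple does react. Hence, w.o.p.\ and up to negligible terms,
\begin{equation}\label{sand}
U-W\le u'(x)\le U-W+6FN^*.
\end{equation}
Here we have used that w.o.p.\ no nearby particle moves further than $\ell\sqrt s/20$ and no distant one reaches $J$. Particles from outside $J$ then alter the count only at places where $f$ is negligible. Likewise $\Phi u(x)$ differs negligibly from $\Phi(P_r\omega)(x)$.

{\em The mean.} Each $f(v,X_i(v))$ is a martingale. So $\bE U=P_S\omega(x)$ and
\[
\bE W=k\sum_A\bE[f(\tau_A,Z_A);\,A\text{ active}],
\]
where $Z_A$ is the site at which $A$ rings. The arguments for (\ref{up}) and (\ref{low}) apply with the weight $f$. Indeed, $f$ changes negligibly along a path in time $\zeta$, and the expected time together during $[\tau_A+\zeta,s]$ is $O(\ell^2)$. Up to negligible terms they give
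\begin{align*}
G(\zeta)\,\bE W&\le k\sum_A\bE\int_\zeta^{s+\zeta}f\,d\Lambda_A,\\
(G(\zeta)+1/\lambda)\,\bE W&\ge k\sum_A\bE\int_r^{s}f\,d\Lambda_A-C\ell^2F\,\bE N_\omega.
\end{align*}
The measure $\sum_A\bE[f\,d\Lambda_A]$ has density $\frac16P_{S-v}q_v(x)$, where
\[
(P_v\omega)^3-Cv^{-1/2}(P_v\omega)^2\le q_v\le(P_v\omega)^3.
\]
The range $\zeta\le v\le r$ contributes at most
\[
\frac Cg\int_\zeta^r\frac{m^2}v\,dv\;P_S\omega(x)\le C\eps^2\ell^2P_S\omega(x)
\]
to $\bE W$. Changing the upper limit of integration to $s+r$, or replacing $G(\zeta)$ by $g$, costs at most $C\eps^2P_S\omega(x)$. Since $\Phi(P_r\omega)\ge P_S\omega/2$, we obtain, up to negligible terms,
\[
(1-C\eps^2\ell^2)\Phi u(x)\le\bE[U-W]\le\Phi u(x)+C\eps^2\sqrt{L/t}.
\]
By Lemma \ref{active}, $F\,\bE N^*\le C\ell\eps^{3/2}\sqrt{L/t}$.

{\em The fluctuations.} Attach the clock and the set $V_A$ of each triple to its first member. Then $U$, $W$ and $N^*$ are functions of $|\omega|$ independent variables. For such a function $Y$, Burkholder's inequality gives
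\[
\|Y-\bE Y\|_p^2\le C_p\sum_i\|Y-Y^{(i)}\|_p^2,\qquad p\ge2,
\]
where $Y^{(i)}$ has the $i^{\mathrm{th}}$ variable resampled. Resampling affects only the triples that contain $i$. Lemma \ref{active} gives $\|N_{\{i\}}\|_p\le C_p$ for every $p$, and so $\|\max_jN_{\{j\}}\|_p\le C_pL^{0.001}$. It follows that $\|Y-Y^{(i)}\|_p\le C_pFL^{0.001}$ for $Y=U-W$ and for $Y=FN^*$. Thus both variables lie within $C_pL^{0.26}t^{-1/2}$ of their means in $p$-norm, for every $p$. Markov's inequality and (\ref{sand}) finish the proof.
\end{proof}

The error in the lower bound is a small {\em fraction} of $\Phi u$ plus far fewer than $\sqrt L$ particles per diffusive length. This is what allows us to start from Lemma \ref{hole}.

\begin{Prop}\label{lln}
For every $p$, $\ \|P_{\eps^2T}\eta_T(0)-\brho(T)\|_p\le C_p\delta\brho(T)$.
\end{Prop}

\begin{proof}
Put $t_j:=T(1+\eps)^{j-N}$, with $N=O(\ell/\eps)$ chosen so that $t_0$ is of order $TL^{-31}$. Write $u_j,s_j,r_j,\phi_j,\Phi_j$ for the objects above at time $t_j$, and put $Q_j:=P_{s_j+r_{j+1}-r_j}$. Then
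\begin{equation}\label{mono}
\begin{split}
(\Phi_jw-\Phi_j\tilde w)^+&\le Q_j(w-\tilde w)^+,\\
\Phi_jw&\ge\Bigl(1-\frac{\kappa s_j}g\min\Bigl\{\|w\|_\infty^2,\frac{\ell^2L}{t_j}\Bigr\}\Bigr)Q_jw,
\end{split}
\end{equation}
and $\Phi_j$ acts on constants as $\phi_j$.

{\em The upper bound.} Let $z_0:=C\sqrt{L/t_0}$ and $z_{j+1}:=\phi_j(z_j)+\gamma\sqrt{L/t_j}$. By (\ref{count}) and Lemma \ref{crowd}, $\|(u_0(0)-z_0)^+\|_p$ is negligible. By Proposition \ref{step}, (\ref{mono}) and translation invariance, $\|(u_j(0)-z_j)^+\|_p$ increases negligibly at each step. The numbers $y_j:=z_j\sqrt{t_j/g}$ satisfy
\[
y_{j+1}=\sqrt{1+\eps}\,\bigl(y_j-\kappa\eps y_j^3+O(\gamma)\bigr),
\]
so $y_N=(2\kappa)^{-1/2}+O(\eps^{1/3})$. Hence $z_N\le(1+\delta)\brho(T)$.

For the lower bound we work on the event that Proposition \ref{step} holds at every step. If $0\le w_{j+1}\le(1-\gamma)\Phi_jw_j$, then by (\ref{mono}) the deficits $d_j:=(w_j-u_j)^+$ satisfy
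\begin{equation}\label{comp}
d_{j+1}\le Q_jd_j+\min\{w_{j+1},L^{0.27}t_j^{-1/2}\}\qquad\text{on }|x|\le L\sqrt T.
\end{equation}
Elsewhere $d_{j+1}\le w_{j+1}$, and that region contributes negligibly below.

{\em Every window acquires some mass.} Let $T_1=t_n$ be a grid time of order $TL^{-0.3}$, and put $H:=\lceil L^{0.4}\rceil$. We claim that w.o.p.
\begin{equation}\label{seed}
\sum_{|x|\le5\ell\sqrt{T_1}}u_n(x)\ge H/2.
\end{equation}
Call a step $i<n$ {\em crowded} if, at time $t_i$, some interval of length $\sqrt{t_i}$ inside $[-3\ell\sqrt{T_1},3\ell\sqrt{T_1}]$ holds $H$ particles.

Suppose first that step $i$ is crowded, and let $\omega$ consist of $H$ such particles. Start from $w_i:=P_{r_i}\omega\le u_i$, and put
\[
w_{j+1}:=(1-\gamma)\bigl(1-CH^2/(\eps L)\bigr)Q_jw_j.
\]
Since $\|w_j\|_\infty\le CH/\sqrt{r_j}$, (\ref{mono}) shows that (\ref{comp}) applies. The total mass of $w_n$ is $(1-o(1))H$. All but a negligible part of $w_j$ lies within distance $\ell\sqrt{t_j}$ of $\omega$. Summing (\ref{comp}) over $x$ and $j$ therefore gives $\sum_xd_n(x)\le CN\ell L^{0.27}=o(H)$, and (\ref{seed}) holds.

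Suppose next that no step is crowded. By Lemma \ref{hole}, w.o.p.\ there is a set $\cD$ of $H$ particles in $[-\sqrt{T_1},\sqrt{T_1}]$ at time $t_0$. Their free paths w.o.p.\ stay within $2\ell\sqrt{T_1}$ of the origin, and in each step they meet only particles that began the step within $3\ell\sqrt{T_1}$. In a step that is not crowded, Lemma \ref{active} applies to those particles with $m=CH$, so that $\theta\le CL^{-0.19}$. Hence w.o.p.\ at most $L^{0.01}(1+H\theta)$ members of $\cD$ are removed in any such step. The total over all steps is $o(H)$, and (\ref{seed}) holds again.

{\em The mass spreads out.} Divide $|x|\le L\sqrt T/2$ into windows of equal length $R\approx11\ell\sqrt{T_1}$. By (\ref{seed}) and translation invariance, w.o.p.\ there is $w_n\le u_n$ that is supported on these windows and has mass $H/2$ on each. Evolve it by $Q_j$, multiplying at each step by $1-\gamma$ and by the factor in (\ref{mono}), until a grid time $T_2$ of order $\ell^4T_1$.

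The first step loses a fraction $O(\eps\ell^2)$ of the mass. After it, $\|w_j\|_\infty\le CH/\sqrt{\eps T_1}$, so the remaining steps lose a fraction $O(N\gamma+\ell^4H^2/(\eps L))=o(1)$. Since $R=o(\sqrt{T_2})$, at time $T_2$ we have $w\ge H/(4R)$ on $|x|\le L\sqrt T/4$.

From time $T_2$ on, use the constant barrier that starts at $H/(4R)$ and obeys
\[
z_{j+1}:=(1-\gamma)z_j(1-\kappa s_jz_j^2/g).
\]
By induction $t_jz_j^2/g$ stays bounded. Summing the recursion for $z_j^{-2}$ gives
\[
z_N^{-2}=(1+O(N\gamma))\bigl(16R^2/H^2+2\kappa(T-T_2)/g\bigr).
\]
As $R^2/H^2=O(\ell^2L^{-0.1}T/g)$, this yields $z_N\ge(1-\delta/2)\brho(T)$. Finally, by (\ref{comp}),
\[
d_N(0)\le C\sum_{j\ge n}L^{0.27}t_j^{-1/2}\le CL^{0.43}T^{-1/2}.
\]
So $u_N(0)\ge(1-\delta)\brho(T)$ w.o.p.
\end{proof}

Applying Proposition \ref{lln} with $t$ in place of $T$, and smoothing further, we obtain
\begin{equation}\label{lln2}
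\|P_v\eta_t(0)-\brho(t)\|_p\le C_p\delta\brho(t),\qquad v\ge\eps t/2.
\end{equation}

\section{Correlation functions}
\label{corr}

To reach the second term of (\ref{dens}) we need relative errors smaller than $L^{-1/2}$. We obtain them from much shorter time steps. Put $d:=Te^{-\ell^2}$ and $a:=Te^{-2\ell^2}$. Then the ratios $\zeta/a$, $a/d$ and $d/T$ are negligible. Define
\[
m_n(t;\cdot):=P_d\rho_n(t-d;\cdot),\qquad m_0:=1.
\]
By (\ref{mom}), $m_n\le C\brho^n$, and $m_n$ is Lipschitz in space with constant $C\brho^n/\sqrt d$.

\begin{Lem}\label{smooth}
If no three coordinates of $\xx$ lie in an interval of length $\sqrt\zeta$, then
\[
|m_n(t;\xx)-\rho_n(t;\xx)|\le C\brho(t)^n\ell^2/L.
\]
\end{Lem}

\begin{proof}
The difference is the expected number of $n$-tuples of $\eta_{t-d}$ whose free paths end at $\xx$ and of which some member is removed. For this, either another particle meets one of the $n$ paths, or three of the paths come together. By (\ref{mom}), the first possibility contributes at most $C\brho^{n+1}\sqrt d$, which is negligible.

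By (\ref{mom}) and reversibility of the walk, the second contributes at most $C\brho^n$ times the probability that three of $n$ walks started from $\xx$ come together within time $d$. By (\ref{up}) and the assumption on $\xx$, this probability is at most $C\log(d/\zeta)/g$.
\end{proof}

Let $\alpha$ be the probability that $V_A$ contains at least one of two given members of $A$. Thus $\alpha=2/3$ if $k=1$, and $\alpha=1$ otherwise. In all three cases $\alpha/\kappa=5-k$. Put
\[
K_n(t;\xx):=\frac\kappa g\sum_im_{n+2}(t;\xx,x_i,x_i)
+\frac\alpha g\sum_{i<j}1\{x_i=x_j\}\,m_{n+1}(t;\xx,x_i).
\]

\begin{Lem}\label{hier}
For $t'\le t\le2t'$, uniformly on $\bZ^n$,
\[
m_n(t)=P_{t-t'}m_n(t')-\int_{t'}^tP_{t-v}K_n(v)\,dv+O(\brho(t)^n\ell^2/L).
\]
\end{Lem}

\begin{proof}
Divide $[t'-d,t-d]$ into steps of length $a$. A shorter final step, if there is one, contributes negligibly by the estimates below. The difference $P_{t-t'}m_n(t')-m_n(t)$ at $\xx$ is the sum of the {\em losses} in these steps. The loss in $[v,v+a]$ is the expected sum, over the $n$-tuples of $\eta_v$ of which some member is removed during the step, of
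\[
f(\yy):=\prod_ip_{t-v-a}(x_i-y_i),
\]
where $\yy$ is the position of their free paths at time $v+a$. Note that $t-v-a\ge d$.

We first make a rough count, using (\ref{mom}) and the Gaussian bounds. To require that a particle outside the tuple meets a given particle during the step costs a factor $C\brho\sqrt a$. To require this of a further member of the tuple costs $C\sqrt{a/(t-v)}$. A ringing triple that meets the tuple involves two such requirements, and their sum over all steps is at most $L^{O(1)}\brho^n$. Any additional requirement brings a negligible factor.

We may therefore ignore the cases in which a second ringing triple meets the tuple or the first triple. We may also move arguments of $f$ or of $m_{n'}$, for any $n'$, by $O(\sqrt a)$, since this brings the negligible factor $\sqrt{a/d}$. The loss is then a sum, over triples $A$ and tuples that meet $A$, of
\[
f\cdot\bP\{\tau_A\le a\}\cdot\bP\{V_A\text{ meets the tuple}\}.
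\]
By (\ref{up}) and (\ref{low}), the sum of $\bP\{\tau_A\le a\}$ over the initial positions of two members of $A$, the third being fixed, is
\begin{equation}\label{rate}
(a/g)(1+O(\ell^2/L)).
\end{equation}

The terms in which all of $A$ lies in the tuple therefore total at most $C\brho^ng^{-1}\sum_va/(t-v)\le C\brho^n\ell^2/L$. In the other terms the particles involved are counted by $\rho_{n+2}(v)$ or by $\rho_{n+1}(v)$. Initial positions with three coordinates within $\sqrt\zeta$ of each other contribute negligibly, because $\zeta/a$ is negligible. So Lemma \ref{smooth} allows us to use $m_{n+2}(v)$ and $m_{n+1}(v)$ instead, and we then move the members of $A$ to a common site.

If $A$ has one member in the tuple, then (\ref{rate}) is multiplied by $1/2$, as the other two members are unordered, and by the probability $k/3$ that the one member is removed. This gives the first term of $K_n$. If $A$ has two members in the tuple, then (\ref{rate}) is multiplied by $\alpha$, which gives the second term.

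Finally, the rough count shows that $m_{n'}(v)$ changes negligibly within a step, so the sum over steps may be replaced by an integral. Since
\[
|P_{t-v}K_n(v)|\le C\brho^n\bigl(v^{-1}+L^{-1/2}(v(t-v))^{-1/2}\bigr),
\]
this integral is $O(\brho^n)$, and shifting its range by $d$ has a negligible effect.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Centre the correlation functions by setting
\[
M_n(t;\xx):=\sum_{B\subset\{1,\ldots,n\}}(-\brho(t))^{n-|B|}m_{|B|}(t;\xx_B),
\qquad
\mu_n(t):=\frac{\|M_n(t)\|_\infty}{\brho(t)^n}.
\]
It helps to write $m_n$ formally as $\langle\prod_i\varphi(x_i)\rangle$, so that $M_n=\langle\prod_i(\varphi(x_i)-\brho)\rangle$. The term $K_n$ then comes from the operator
\[
\frac1g\sum_z\varphi(z)^3\Bigl(\kappa\,\partial_{\varphi(z)}+\frac\alpha2\,\partial^2_{\varphi(z)}\Bigr).
\]
Expand $\varphi^3$ about $\brho$, and use $\brho'=-\kappa\brho^3/g$ and $3\kappa\brho^2/g=3/(2t)$. Lemma \ref{hier} becomes
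\begin{equation}\label{duh}
\begin{split}
M_n(t)&=\Bigl(\frac{t'}t\Bigr)^{3n/2}P_{t-t'}M_n(t')\\
&\qquad-\int_{t'}^t\Bigl(\frac vt\Bigr)^{3n/2}P_{t-v}R_n(v)\,dv+O(\brho(t)^n\ell^2/L),
\end{split}
\end{equation}
where
\begin{align*}
R_n(\xx)&:=\frac\kappa g\sum_i\bigl(3\brho M_{n+1}(\xx,x_i)+M_{n+2}(\xx,x_i,x_i)\bigr)\\
&\qquad+\frac\alpha g\sum_{i<j}1\{x_i=x_j\}\sum_{q=0}^3\binom3q\brho^{3-q}M_{n-2+q}(\xx^{ij},x_i^{(q)}).
\end{align*}
Here $\xx^{ij}$ is $\xx$ without its coordinates $i$ and $j$, and $x_i^{(q)}$ is $x_i$ repeated $q$ times.

To justify (\ref{duh}) for $t\le2t'$, subtract from each $m_n(t)$ its error term in Lemma \ref{hier}. The resulting functions are differentiable in $t$, and the product rule applies to them. For larger $t/t'$, concatenate. A relative error made at time $v$ is damped by the factor $(v/t)^n$, so these errors are summable.

In what follows, $\mu_n$ stands for a supremum over $t\in[TL^{-C_0},T]$, with $C_0$ larger on the right of an inequality than on the left. Since $C_0$ is arbitrary and we use each inequality finitely often, this causes no difficulty. We know that $\mu_n\le C_n$.

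Take first $t'=(1-\eps)t$. The function $P_{t-t'}M_n(t')$ is the expectation of a centred sum over distinct particles of $\eta_{t'-d}$, with the kernel $p:=p_{\eps t+d}$. By inclusion--exclusion, this sum is a linear combination, over the partitions of $\{1,\ldots,n\}$, of products with one factor for each block. A singleton $\{i\}$ gives the factor $P_{\eps t+d}\eta_{t'-d}(x_i)-\brho(t')$. A block $B$ with $|B|\ge2$ gives $\sum_y\prod_{i\in B}p(x_i-y)$, the sum being over particles, and this has $p$-norm at most
\[
C\brho\,(\eps t)^{-(|B|-1)/2}\le C(\delta\brho)^{|B|}.
\]
By (\ref{lln2}) and H\"older's inequality, $\|P_{t-t'}M_n(t')\|_\infty\le C(\delta\brho)^n$. So (\ref{duh}) gives
\[
\mu_n\le C\bigl(\delta^n+\eps(\mu_{n+1}+\mu_{n+2})+\sqrt\eps\,L^{-1/2}\bigr).
\]
Hence $\mu_n\le C\delta$ for all $n\ge1$. Iterating the inequality $100$ times shows that $\mu_n\le C\delta L^{-1/2}$ for $n\ge400$.

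Now take $t'=t/L$. For $n\ge3$, every $M_q$ that occurs in $R_n$ has $q\ge1$. So (\ref{duh}) gives
\[
\mu_n\le C\bigl(\mu_{n+1}+\mu_{n+2}+\delta L^{-1/2}\bigr).
\]
By downward induction, $\mu_n\le C\delta L^{-1/2}$ for all $n\ge3$.

For $n=2$, the only term of $R_2$ that matters is therefore $\alpha g^{-1}\brho^31\{x_1=x_2\}$, and
\begin{equation}\label{M2}
M_2(t;0,x)=-\frac{(5-k)\brho(t)}{2t}\int_0^t\Bigl(\frac vt\Bigr)^{3/2}p_{2(t-v)}(x)\,dv+O\Bigl(\frac{\delta\brho(t)}{\sqrt t}\Bigr).
\end{equation}
By the local central limit theorem and $\int_0^1y^{3/2}(1-y)^{-1/2}dy=3\pi/8$,
\[
M_2(t;0,0)=-\frac{3\sqrt\pi\,(5-k)\,\brho(t)}{32\,\sigma\sqrt t}\,(1+O(\delta)).
\]
For $n=1$, (\ref{duh}) now reads
\begin{align*}
M_1(T)&=-\int_{T/L}^T\Bigl(\frac vT\Bigr)^{3/2}\frac{3\,M_2(v;0,0)}{2v\,\brho(v)}\,dv+O\Bigl(\frac\delta{\sqrt T}\Bigr)\\
&=\frac{9\sqrt\pi\,(5-k)}{64\,\sigma\sqrt T}+O\Bigl(\frac\delta{\sqrt T}\Bigr).
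\end{align*}
Since $m_1=\brho+M_1$, Lemma \ref{smooth} gives (\ref{dens}). Since $m_2-m_1^2=M_2-M_1^2$, Lemma \ref{smooth} and (\ref{M2}) give (\ref{pair}).

Lastly, $\mu_n\le C\delta$ and Lemma \ref{smooth} show that $\rho_n(T;\xx)/\rho(T)^n\to1$ whenever no three coordinates are within $\sqrt\zeta$ of each other. The ratio is bounded everywhere, and $\rho(T)\sqrt\zeta\to0$. So the joint factorial moments of the rescaled counts in disjoint intervals converge to those of the Poisson process.
\end{proof}

\section{Triple reactions with Poisson immigration}
\label{imm}

Suppose now that new particles also arrive at each site according to a Poisson process of rate $h$. Write $\rho^h(t)$ for the density at time $t$. The following is the counterpart for triple reactions of the mean density computed in \cite[Section 4]{EZ04}.

\begin{Theo}\label{immth}
Put
\[
\rho_*:=\left(\frac{2h\log(1/h)}{\pi\sqrt3\,k\sigma^2}\right)^{1/3}.
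\]
As $h\downarrow0$, uniformly in $t\ge1/h$,
\[
\rho^h(t)=\rho_*+\frac{5-k}{2\sigma}\Bigl(\frac{h}{6\rho_*}\Bigr)^{1/2}\Bigl(1+O\bigl((\log(1/h))^{-1/400}\bigr)\Bigr).
\]
The same formula holds for the density of any subsequential limit in distribution of $\eta_t$ as $t\to\infty$.
\end{Theo}

\begin{proof}
Define $T$ by $hT^{3/2}=\sqrt{\log T}$, and keep the notation $L$, $\ell$, $g$, $\eps$, $\delta$. Let $\brho$ now be the constant $(gh/\kappa)^{1/3}$, and put $\beta:=\kappa\brho^2/g=h/\brho$. Then $\brho=\rho_*(1+O(\ell/L))$ is of order $\sqrt{L/T}$, and $\beta$ is of order $1/T$. We work in the time interval $[t-LT,t]$, and use $T$ wherever $t$ served as a scale. We go through the changes to Sections \ref{crude}--\ref{corr}.

Lemma \ref{crowd} holds with $t\wedge T$ in the conditions on $I$ and $M$. Indeed, immigrants add $O(hb^3)$ to $\bE N_2$ and $O(Khb^3)$ to $\bE N_1$. For $b\le\sqrt T$ we have $hb^3=O(\sqrt{\log b})$, so these terms are absorbed by enlarging $C$. After time $T$ we repeat the induction step with $b=\sqrt T/2$. Since $hT=\sqrt{L/T}$, restarting a time $T/2$ earlier gives (\ref{mom}) and (\ref{count}) with $T$ in place of $t$ in the bounds. The uniform moment bounds reduce the last assertion of the theorem to the first.

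In Proposition \ref{step} take $s=\eps T$ and $r=r'=\eps^2T$. Add to $\omega$ the immigrants that arrive in $J$ during the step. Their number is w.o.p.\ within $L^{0.26}$ of its mean, which is $O(\eps\ell\sqrt{\eps L})$. Given this number they are independent, with uniform places and times of arrival, and their density is $O(\eps\sqrt{L/T})$. So the proofs of Lemma \ref{active} and of the fluctuation bound are unchanged. The expected number of active triples that contain an immigrant is $O(\eps^2\ell\sqrt{\eps L})$, which is the bound we used for $\bE N^*$. We conclude that w.o.p.
\[
|u'(x)-\Phi u(x)-hs|\le\gamma\sqrt{L/T}.
\]
Compare $u$, as in the upper bound of Proposition \ref{lln}, with the constant barriers
\[
z_{j+1}=\phi(z_j)+hs\pm\gamma\sqrt{L/T},
\]
started from $C\sqrt{L/T}$ and from $0$. After a time $O(\ell T)$, both are within $O(\eps^{1/3}\brho)$ of $\brho$. This gives (\ref{lln2}) for $v\ge\eps T/2$, with no need for Lemma \ref{hole}.

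The immigrants that arrive during a period of length $d$ have negligible density, so Lemma \ref{smooth} still holds. In Lemma \ref{hier}, the function $K_n$ acquires the term $-h\sum_im_{n-1}(\xx^{i})$, where $\xx^i$ is $\xx$ without its $i^{\mathrm{th}}$ coordinate. An immigrant that reacts in its own step involves an additional requirement and may be ignored.

When we pass to $M_n$, the new term cancels against $\kappa\brho^3/g=h$. So (\ref{duh}) holds with the same $R_n$, and with $e^{-3n\beta(t-v)}$ in place of $(v/t)^{3n/2}$. Using the lags $t-t'=\eps T$ and $t-t'=\ell^2T$, we find as before that $\mu_n\le C\delta$ for $n\ge1$ and $\mu_n\le C\delta L^{-1/2}$ for $n\ge3$. Hence
\begin{align*}
M_2(t;0,0)&=-\frac{\alpha\brho^3}g\int_0^\infty\frac{e^{-6\beta w}\,dw}{\sqrt{4\pi\sigma^2w}}\,(1+O(\delta))\\
&=-\frac{(5-k)\,\brho}{2\sigma}\sqrt{\frac\beta6}\,(1+O(\delta)).
\end{align*}
The equation for $n=1$ gives $M_1=-M_2(t;0,0)/\brho+O(\delta/\sqrt T)$, which is the assertion.
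\end{proof}

\end{document}
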